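\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\def\norm#1{\left\Vert#1\right\Vert}
\def\e{{\varepsilon}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\U{{\mathcal U}}
\def\one{{\mathbf 1}}
\def\b{\beta^{(2)}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Homology of inner amenable groups]{On the $\ell^2$-Betti numbers and
the homology growth of inner amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\thanks{{\it 2020 Mathematics Subject Classification.}
43A07, 20J05, 20F65, 46L10.}

\begin{abstract}
The first $\ell^2$-Betti number of an inner amenable group is known to be
zero. We settle the question of higher degrees: all $\ell^2$-Betti numbers of
such a group vanish. In particular, an ICC group with a non-zero
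$\ell^2$-Betti number has a factor without property Gamma. Under the usual
finiteness assumptions, the same construction shows that along residual chains
of an inner amenable group the Betti numbers over any field, and the logarithm
of the torsion in homology, grow sublinearly in every degree. We also prove
that the vanishing of the $n$-th $\ell^2$-Betti number passes to a group from
the stabilizers of an amenable action.
\\[3mm]
{\it R\'esum\'e.} Nous montrons que tous les nombres de Betti $\ell^2$ d'un
groupe int\'erieurement moyennable sont nuls. Sous les hypoth\`eses de finitude
usuelles, les nombres de Betti sur un corps quelconque et le logarithme de la
torsion homologique croissent de fa\c con sous-lin\'eaire le long des
cha\^\i nes r\'esiduelles, en tout degr\'e. Enfin, l'annulation du $n$-i\`eme
nombre de Betti $\ell^2$ passe des stabilisateurs d'une action moyennable au
groupe entier.
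\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a countable discrete group. A $G$-set $Y$ is {\it amenable in the
sense of Eymard and Greenleaf} \cite{Ey} if there is a $G$-invariant mean on
$\ell^\infty(Y)$. The group $G$ is {\it inner amenable} \cite{Ef,TD} if it
carries a conjugation invariant mean vanishing on finite sets. Infinite
amenable groups, groups with infinite centre and Thompson's group $F$ are inner
amenable. So is every group with infinite non-trivial conjugacy classes (ICC)
whose von Neumann algebra has property Gamma.

In 1986 Cheeger and Gromov \cite{CG} proved that all $\ell^2$-Betti numbers
$\b_n(G)$ vanish when $G$ has an infinite amenable normal subgroup. For inner
amenable $G$, Chifan, Sinclair and Udrea \cite{CSU} obtained $\b_1(G)=0$, and
Tucker-Drob \cite{TD} showed that $G$ has fixed price one. (For a recent
counterpart in von Neumann algebras, see \cite{HK}.) These results concern
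degree one, and they leave the following question.
\begin{itemize}
\item[{\bf Q 1.}] {\it Let $G$ be inner amenable. Is $\b_n(G)=0$ for all $n$?}
\end{itemize}
The answer is known for linear groups, where \cite{TD} provides an infinite
amenable normal subgroup. By Gaboriau's work \cite{Ga} it is also known for
groups having a stable action in the sense of Jones and Schmidt, but not every
inner amenable group has one \cite{Ki}. To our knowledge the general case has
been open for each $n\geq 2$.

A {\it residual chain} is a decreasing sequence of normal subgroups of finite
index with trivial intersection. The integral form of Q 1 reads:
\begin{itemize}
\item[{\bf Q 2.}] {\it Let $(N_k)$ be a residual chain in an inner amenable
group $G$ of type $FP_{n+1}$, and let $\F$ be a field. Do the ratios
\[\frac{\dim_\F H_n(N_k;\F)}{[G:N_k]}\quad\mbox{and}\quad
\frac{\log|\tors H_n(N_k;\Z)|}{[G:N_k]}\]
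tend to zero?}
\end{itemize}
Torsion growth in amenable groups was treated by Kar, Kropholler and Nikolov
\cite{KKN}. For virtually torsion-free inner amenable groups, Uschold
\cite{Us} proved vanishing in degree one, using the cheap rebuilding method of
Ab\'ert, Bergeron, Fraczyk and Gaboriau \cite{ABFG}.

Our third question is related to the idea by which Pestov \cite{Pe} answered a question
of Eymard, answered independently by Monod and Popa \cite{MP}. A sum
$\bigoplus_i\ell^2(G/H_i)$ may almost have invariant vectors although no
summand does, because each finite subset of $G$ may be served by its own
subgroup $H_i$. Inner amenability is a property of this kind, the $H_i$ being
centralizers. A cycle involves only finitely many simplices, so one can hope
that such a family controls homology as well as a single subgroup would.
\begin{itemize}
\item[{\bf Q 3.}] {\it Fix $n$, and let $Y$ be an amenable $G$-set all of
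whose stabilizers satisfy $\b_n(G_y)=0$. Is $\b_n(G)=0$?}
\end{itemize}
The closest result we know is due to Bowen \cite{Bo}. He derived uniform lower
bounds for Cheeger constants of manifolds from a non-zero $\ell^2$-Betti
number, assuming residual finiteness and a condition on all finitely generated
subgroups.

We answer the three questions in the affirmative. The obstacle is that
cocycles are unbounded and cannot be averaged against a mean. We choose one
member of the family at random instead of averaging, and we measure errors by
rank instead of norm.

\subsection*{\bf Remark} The random choice in Section \ref{labels} is the
coupling of Kleinberg and Tardos \cite{KlT}, in the form found in \cite{AS}.
The link between amenable $G$-sets and almost invariant sets of generalized
Bernoulli shifts is due to Kechris and Tsankov \cite{KT}. The use of rank and
of cocycles with values in affiliated operators comes from \cite{Th,PT}. Small
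measured complexes have been used to bound homology in \cite{Ga,Sa,LLMSU}, and
the shrinking of cyclic subgroups in \ref{caseb} is akin to that in
\cite{ABFG}.

\section{Reminders and notation}

\subsection{\label{reiter}}
A $G$-set $Y$ is amenable exactly when it satisfies Reiter's condition: given
a finite $F\subseteq G$ and $\e>0$, some finitely supported probability
measure $p$ on $Y$ has $\norm{gp-p}_1<\e$ for all $g\in F$. It is equivalent to
ask that $\ell^2(Y)$ almost have invariant vectors.

A $G$-set receiving an equivariant map from an amenable one is amenable. If an
amenable $G$-set is covered by finitely many invariant subsets, then one of
them has positive mean, and so is amenable.

\subsection{\label{prism}}
An {\it $n$-simplex} is a tuple $\sigma=(g_0,\ldots,g_n)\in G^{n+1}$,
repetitions being allowed. It is {\it based} if $g_0=e$. The group $G$ acts on
simplices by left translation, and each orbit contains exactly one based
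simplex. With the usual boundary $\partial$, the groups $C_n=\Z[G^{n+1}]$ form
a free resolution of $\Z$ over $G$, and over each subgroup of $G$.

Any map $\varphi\colon G\to G$, applied to the vertices, gives a chain map of
$C_\ast$, denoted by the same letter. The prism operator
\[D_\varphi(g_0,\ldots,g_m)=\sum_{i=0}^m(-1)^i
(g_0,\ldots,g_i,\varphi(g_i),\ldots,\varphi(g_m))\]
satisfies $\partial D_\varphi+D_\varphi\partial=\varphi-{\mathrm{id}}$.

\subsection{\label{rank}}
For a von Neumann algebra $M$ with a faithful normal tracial state, let
$\U(M)$ be the algebra of affiliated operators. The {\it rank} $\rk x$ of
$x\in\U(M)$ is the trace of its support projection. It vanishes only for
$x=0$, and
\[\rk(x+y)\leq\rk x+\rk y,\qquad \rk(xyz)\leq\rk y.\]
We write $\U G$ for $\U(LG)$, where $LG$ is the group von Neumann algebra, and
$u_g$ for the canonical unitaries.

Let $G$ act on a probability space $(\Omega,\PP)$ preserving the measure, and
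put $M=L^\infty(\Omega)\rtimes G$. Then $\U G\subseteq\U(M)$, and the inclusion
preserves rank. For an event $A$ one has $\rk\one_A=\PP(A)$ and
$u_g\one_A=\one_{gA}u_g$. A {\it cochain} with values in $\U G$ or $\U(M)$ is
an additive map $b$ defined on some $C_m$. It is {\it equivariant} if
$b(g\sigma)=u_gb(\sigma)$.

\subsection{\label{pairing}}
{\it {\rm (i)} If $\b_n(G)\neq0$, there exist based $n$-simplices
$\sigma_1,\ldots,\sigma_d$, a cycle $\sum_jz_j\otimes\sigma_j$ in
$\U G\otimes_{\Z G}C_n$, and an equivariant cocycle $c\colon C_n\to\U G$, such
that
\[a:=\sum_{j=1}^d z_j\,c(\sigma_j)\neq0.\]
{\rm (ii)} If $H$ is a subgroup of $G$ with $\b_n(H)=0$, then
$H^n(H;\U G)=0$.}
\smallskip

Both assertions follow from three standard facts (\cite{Lu}, Chapters 6 and 8;
\cite{Th}; \cite{PT}, Section 2). First, for every subgroup $H$ the
$\U G$-module $H_n(H;\U G)$ has dimension $\b_n(H)$. Second, $\U G$ is
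self-injective, so that evaluation gives an isomorphism
\[H^n(H;\U G)\cong\Hom_{\U G}(H_n(H;\U G),\U G).\]
Third, a $\U G$-module has dimension zero if and only if it has no non-zero
homomorphism to $\U G$.

For $n\geq1$, the cycle condition in (i) implies that
\begin{equation}\label{cycle}
\sum_jz_j\,b(\partial\sigma_j)=0
\end{equation}
for every equivariant cochain $b\colon C_{n-1}\to\U(M)$, with $M$ any crossed
product as in \ref{rank}.

\subsection{\label{gabber}}
{\it If a subgroup $A$ of $\Z^m$ is generated by vectors of Euclidean length at
most $R$, where $R\geq1$, then $|\tors(\Z^m/A)|\leq R^m$.}
\smallskip

This is Gabber's lemma \cite{So}. Let $A'$ be spanned by a maximal independent
set of the generators, and let $\bar A$ consist of the integer points in the
real span of $A$. The torsion has order $[\bar A:A]\leq[\bar A:A']$. The
covolume of $\bar A$ is at least $1$, and that of $A'$ is at most $R^m$ by
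Hadamard's inequality.

\section{Random labels}\label{labels}

\subsection{\label{clocks}}
Given a countable $G$-set $I$, let $\Omega=(0,\infty)^I$, and let $\PP$ make
the coordinates $\omega_i$ independent exponential variables of mean one. The
action $(g\omega)_i=\omega_{g^{-1}i}$ preserves $\PP$.

Let $Y\subseteq I$ be invariant, and let $p$ be a probability measure on $Y$
with finite support $S$. Define $y_\omega(e)$ as the point $y\in S$ minimizing
$\omega_y/p(y)$, ties being broken by a fixed order on $S$. The minimum value
is again exponential of mean one. The {\it label} of $g\in G$ is
\[y_\omega(g)=g\,y_{g^{-1}\omega}(e)\in gS.\]
Thus $y_{h\omega}(hg)=h\,y_\omega(g)$, and almost surely $y_\omega(g)$ is the
unique minimizer of $\omega_y/(gp)(y)$. We often omit the subscript $\omega$.

\subsection{\label{coupling}}
{\it For every $g\in G$ one has $\PP\{y(g)\neq y(e)\}\leq\norm{gp-p}_1$.}
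\smallskip

Put $q=gp$, and let $y$ lie in the supports of both $p$ and $q$. Up to a null
set, the two labels equal $y$ exactly when
$\omega_x>\omega_y\max\{p(x)/p(y),q(x)/q(y)\}$ for all $x\neq y$ in $Y$. This
has probability
\[\Bigl(\sum_{x\in Y}\max\Bigl\{\frac{p(x)}{p(y)},\frac{q(x)}{q(y)}\Bigr\}
\Bigr)^{-1}\geq\frac{\min\{p(y),q(y)\}}{\sum_x\max\{p(x),q(x)\}}.\]
Sum over $y$, and write $\norm{p-q}_1=2\theta$. The labels agree with
probability at least $(1-\theta)/(1+\theta)\geq1-2\theta$.

\subsection{\label{good}}
Call a simplex {\it good} if all its vertices have the same label, and
{\it bad} otherwise. By \ref{reiter} and \ref{coupling}, if $Y$ is amenable,
then $p$ can be chosen so that each of finitely many prescribed based
simplices is bad with probability less than a prescribed $\e>0$.

\subsection{\label{transfer}}
{\it If $Y$ is an amenable $G$-set and $\b_n(G_y)=0$ for all $y\in Y$, then
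$\b_n(G)=0$.}
\smallskip

For $n=0$ this says that a group with an infinite subgroup is infinite. Let
$n\geq1$, suppose $\b_n(G)\neq0$, and take $\sigma_j,z_j,c,a$ from
\ref{pairing}.(i). By Reiter's condition we may assume $Y$ countable. Put
$I=Y$, and choose $p$ so that every $\sigma_j$ is bad with probability less
than $\e$.

By \ref{pairing}.(ii), for each $y$ there is a $G_y$-equivariant cochain
$b_y\colon C_{n-1}\to\U G$ with $b_y\circ\partial=c$. Choosing it at one point
of each orbit and translating, we arrange that $b_{hy}(h\tau)=u_hb_y(\tau)$
for all $h\in G$. For an $(n-1)$-simplex $\tau$ with first vertex $g$, set
\[b(\tau)=\sum_{y\in gS}\one_{\{y(g)=y\}}\,b_y(\tau)\in\U(M).\]
This cochain is $G$-equivariant, because $h\{y(g)=y\}=\{y(hg)=hy\}$.

If $A$ is the event that all vertices of $\sigma_j$ have a given label $y$,
then
\[\one_A\,b(\partial\sigma_j)=\one_A\,b_y(\partial\sigma_j)
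=\one_A\,c(\sigma_j).\]
Hence $c(\sigma_j)-b(\partial\sigma_j)$ is annihilated on the left by the
indicator of the event that $\sigma_j$ is good, and its rank is less than
$\e$. By \eqref{cycle},
\[\rk a=\rk\sum_jz_j\bigl(c(\sigma_j)-b(\partial\sigma_j)\bigr)\leq d\e.\]
Neither $a$ nor $d$ depends on $\e$. So $a=0$, a contradiction.

\subsection{}
This answers Q 3. In the terms of \cite{Pe}: when $\b_n(G)\neq0$, the sum of
the modules $\ell^2(G/H)$ over {\it all} subgroups with $\b_n(H)=0$ does not
almost have invariant vectors.

It also answers Q 1 for torsion-free $G$. Indeed, let $G$ act on
$G\setminus\{e\}$ by conjugation. Every stabilizer has infinite centre, so the
theorem of Cheeger and Gromov applies to it. For groups with torsion, and for
Q 2, we need a more geometric use of the labels.

\section{The collapsing map}

\subsection{\label{local}}
Let $I$ and $\Omega$ be as in \ref{clocks}. A {\it local map} over $I$ is a
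family of maps $\varphi_\omega\colon G\to G$, $\omega\in\Omega$, of the form
\[\varphi_\omega(g)=g\,f(g^{-1}\omega),\]
where $f\colon\Omega\to G$ is a Borel function of finitely many coordinates
taking finitely many values. Then
$\varphi_{h\omega}(hg)=h\varphi_\omega(g)$ for all $\omega,g,h$.

For a based $n$-simplex $\sigma$, put
\[\vol(\varphi,\sigma)=\sum_{\rho\ \mathrm{based}}
\PP\{\rho\in\varphi_\omega(G\sigma)\}.\]
This is the expected number of based simplices in the image of the orbit of
$\sigma$, counted {\it without} multiplicity. If $\varphi_\omega(h\sigma)$ is
based, then $h^{-1}$ is a value of $f$. Consequently only finitely many of the
events in the sum are non-empty, and each depends on finitely many
coordinates.

Call $I$ {\it standard} if it is a finite disjoint union of invariant subsets
of the following $G$-sets: $G$ under left translation, the powers $G^r$ under
simultaneous conjugation, and the set of finite subgroups of $G$ under
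conjugation.

\subsection{\label{collapse}}
{\it Let $G$ be inner amenable, let $\Sigma$ be a finite set of based
$n$-simplices, and let $\e>0$. There is a local map $\varphi$ over a standard
$G$-set such that $\vol(\varphi,\sigma)<3\e$ for all $\sigma\in\Sigma$.}
\smallskip

The proof occupies the rest of this section.

\subsection{\label{transport}}
We use the following form of the mass transport principle.
\smallskip

{\it Let $\Psi_\omega\colon G\to G^{n+1}$ be measurable in $\omega$, with
$\Psi_{g\omega}(gh)=g\Psi_\omega(h)$ almost surely, and let $A$ be an event.
The expected number of $h\in G$ such that $h^{-1}\omega\in A$ and
$\Psi_\omega(h)$ is based equals $\PP(A)$.}
\smallskip

By invariance of $\PP$, this number is
$\sum_h\PP\{\omega\in A,\ h\Psi_\omega(e)\mbox{ is based}\}$. For each
$\omega$, exactly one translate of $\Psi_\omega(e)$ is based.

\subsection{\label{three}}
{\it Let $G$ be inner amenable and $r\geq1$. For $y\in G^r$, denote by $L_y$
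the subgroup generated by the entries of $y$. At least one of the following
sets is amenable under conjugation by $G$:
\begin{enumerate}
\item[(a)] the set of finite subgroups of order at least $r$;
\item[(b)] the set of elements of infinite order;
\item[(c)] the set of $y\in G^r$ having infinitely many $L_y$-conjugates.
\end{enumerate}}

Integrate in each variable in turn against a conjugation invariant mean which
vanishes on finite sets. This gives an invariant mean on $G^r$, concentrated
on the tuples with distinct entries. Let $y$ be such a tuple. Its stabilizer
in $L_y$ is the centre of $L_y$. If $y$ is not in the set (c), this centre has
finite index, and so is finitely generated. Then $L_y$ is either finite, of
order at least $r$, or contains an element of infinite order.

By \ref{reiter}, the tuples of one of these three kinds form an amenable
$G$-set. Those with $L_y$ finite are sent equivariantly to (a) by
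$y\mapsto L_y$. Fix an enumeration $w_1,w_2,\ldots$ of the group words in $r$
letters. The tuples for which $L_y$ has an element of infinite order are sent
equivariantly to (b) by taking the first $w_i(y)$ of infinite order. This
proves the statement.

\subsection{\label{plan}}
Choose $t>0$ with $\exp(-t)<\e$, and then an integer $r>t/\e$. Let $Y$ be an
amenable $G$-set given by \ref{three}. By \ref{good}, choose $p$, with support
$S\subseteq Y$, so that each $\sigma\in\Sigma$ is bad with probability less
than $\e$.

In each of the three cases we take $I=Y\sqcup J$. The coordinates in $Y$
determine the labels. Those in $J$, which are independent of the labels, are
written $\eta_j$. The rules defining $\varphi$ will be equivariant and
unambiguous outside the null set where two coordinates coincide. On that set
we break ties at $g=e$ by a fixed order, and extend by the formula in
\ref{local}.

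We will declare certain good simplices {\it regular}, in such a way that
$h\sigma$ is regular for $\omega$ exactly when $\sigma$ is regular for
$h^{-1}\omega$. For each $\sigma\in\Sigma$ we will check two estimates.
\begin{enumerate}
\item[(R1)] The probability that $\sigma$ is not regular is less than $2\e$.
\item[(R2)] The expected number of distinct based simplices
$\varphi(h\sigma)$, with $h\sigma$ regular, is less than $\e$.
\end{enumerate}
By (R1) and \ref{transport}, applied to $\Psi(h)=\varphi(h\sigma)$, the
remaining translates contribute less than $2\e$ to $\vol(\varphi,\sigma)$. So
the two estimates imply \ref{collapse}.

\subsection{}
In case (a), let $J=G$ with left translation. For a finite subgroup $L$, let
$\psi_L(g)$ be the point of the coset $Lg$ where $\eta$ is smallest. Put
\[\varphi(g)=\psi_{y(g)}(g).\]
This is a local map. A good simplex with first vertex $h$ and label $L$ is
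regular if $\omega_L\leq t\,p(h^{-1}Lh)$. The minimum in \ref{clocks} exceeds
$t$ with probability $\exp(-t)$, which gives (R1).

Suppose that $h\sigma$ is regular with label $L$, and that
$\rho=\varphi(h\sigma)$ is based. Then $e=\psi_L(h)\in Lh$, so $h\in L$. It
follows that
\[\rho=\psi_L(\sigma),\qquad \omega_L\leq t\,p(L),\qquad \psi_L(e)=e.\]
Thus $L$ determines $\rho$. For a fixed $L$, the last two conditions are
independent events, of probabilities at most $t\,p(L)$ and $1/|L|$. The
expected number of simplices $\rho$ is therefore at most
$\sum_Lt\,p(L)/|L|\leq t/r<\e$, which is (R2).

\subsection{\label{caseb}}
In case (b), again let $J=G$ with left translation. Choose $\delta>0$ with
$(n+1)|S|\delta<\e$, and call $g\in G$ {\it marked} if $\eta_g<\delta$. This
has probability at most $\delta$. For $y$ of infinite order, let $\psi_y(g)$
be the first marked point among $g,yg,y^2g,\ldots$; it exists almost surely.
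Choose $m$ with $(n+1)\exp(-\delta m)<\e$. Put $\varphi(g)=\psi_{y(g)}(g)$ if
the mark is found among the first $m$ points, and $\varphi(g)=g$ otherwise.
This is a local map.

A good simplex is regular if the mark is found among the first $m$ points at
each of its vertices. At a given vertex the search fails with probability
$\exp(-\delta m)$, which gives (R1).

Let $h\sigma$ be regular with label $y$, so that $s=h^{-1}yh\in S$. Let
$i\geq0$ be the least exponent for which $y^ih\sigma$ has a marked vertex, and
put $k=y^ih$. No vertex has yet passed a mark, and $ksk^{-1}=y$. Hence
\[\varphi(h\sigma)=\psi_y(h\sigma)=\psi_y(k\sigma)=\Psi^s(k),
\quad\mbox{where }\Psi^s(k):=\psi_{ksk^{-1}}(k\sigma).\]
For each $s\in S$, apply \ref{transport} to $\Psi^s$ and to the event that
$\sigma$ has a marked vertex. The expected number in (R2) is at most
$|S|(n+1)\delta<\e$.

\subsection{}
In case (c), let $J$ be a second copy of $Y$. Choose $\delta>0$ with
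$|S|\delta<\e$, and call a tuple $y$ {\it marked} if $\eta_y<\delta$. Since
$y\in Y$ has infinitely many $L_y$-conjugates, almost surely one of them is
marked. Let $i(y)$ be the least $i$ such that $w_i(y)\,y\,w_i(y)^{-1}$ is
marked, and put $\ell(y)=w_{i(y)}(y)$. Then
\[i_{h\omega}(hyh^{-1})=i_\omega(y),\qquad
\ell_{h\omega}(hyh^{-1})=h\,\ell_\omega(y)\,h^{-1}.\]
Choose $m$ so that $\PP\{i(s)>m\}<\e$ for all $s\in S$. Put
$\varphi(g)=\ell(y(g))\,g$ if $i(y(g))\leq m$, and $\varphi(g)=g$ otherwise.
This is a local map. A good simplex with label $y$ is regular if $i(y)\leq m$.
As marks and labels are independent, (R1) holds.

Let $h\sigma$ be regular with label $y$. Its image is $\ell(y)h\sigma$. If this
image is based, then $\ell(y)=h^{-1}$. In that event the image is $\sigma$
itself, and the tuple $h^{-1}yh\in S$ is marked. The probability that $S$
contains a marked tuple is at most $|S|\delta<\e$. This gives (R2) and
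completes the proof of \ref{collapse}.

\section{$\ell^2$-Betti numbers}

\subsection{\label{main}}
{\it If $G$ is inner amenable, then $\b_n(G)=0$ for every $n\geq0$.}
\smallskip

As $G$ is infinite, $\b_0(G)=0$. Suppose $\b_n(G)\neq0$ for some $n\geq1$, and
take $\sigma_j,z_j,c,a$ from \ref{pairing}.(i). We show below that every local
map satisfies
\begin{equation}\label{bound}
\rk a\leq\sum_{j=1}^d\vol(\varphi,\sigma_j).
\end{equation}
By \ref{collapse} the right side can be made arbitrarily small. Hence $a=0$,
which is a contradiction.

\subsection{}
Let $M=L^\infty(\Omega)\rtimes G$. For a random chain
$\kappa\colon\Omega\to C_n$ taking finitely many values, write
\[c[\kappa]=\sum_{x\in C_n}\one_{\{\kappa=x\}}\,c(x)\in\U(M).\]
This expression is additive in $\kappa$ and vanishes if all values of $\kappa$
are boundaries. Also, $u_hc[\kappa]=c[\kappa']$, where
$\kappa'_\omega=h\kappa_{h^{-1}\omega}$.

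Since $\varphi$ is equivariant, so is the cochain $b(\tau)=c[D_\varphi\tau]$
on $C_{n-1}$. By \ref{prism}, $b(\partial\sigma)=c[\varphi(\sigma)]-c(\sigma)$.
Now \eqref{cycle} gives
\[a=\sum_jz_j\,c[\varphi(\sigma_j)].\]

\subsection{}
Write each possible value of $\varphi(\sigma_j)$ as $h\rho$ with $\rho$ based.
Then
\begin{eqnarray*}
c[\varphi(\sigma_j)]&=&\sum_{\rho}\sum_h
\one_{\{\varphi(\sigma_j)=h\rho\}}\,u_h\,c(\rho)\\
&=&\sum_{\rho}\Bigl(\sum_hu_h\,
\one_{\{\varphi(h^{-1}\sigma_j)=\rho\}}\Bigr)c(\rho),
\end{eqnarray*}
all sums being finite. The operator in parentheses is unchanged when
multiplied on the right by the indicator of
$\{\rho\in\varphi(G\sigma_j)\}$. Its rank is thus at most the probability of
that event. Summing over $\rho$, we get
$\rk c[\varphi(\sigma_j)]\leq\vol(\varphi,\sigma_j)$. This proves
\eqref{bound}, and answers Q 1.

\subsection{}
The $\ell^2$-Euler--Poincar\'e formula \cite{Lu} gives a first consequence:
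{\it an inner amenable group with a finite classifying space has Euler
characteristic zero.}

For a second, let $G$ be an ICC group which is not inner amenable. Effros
\cite{Ef} proved that $LG$ does not have property Gamma. Choda \cite{Ch} proved
the same for $L^\infty(X)\rtimes G$, whenever the action on $X$ is free,
probability measure preserving and strongly ergodic. By \ref{main}, {\it both
conclusions hold for every ICC group with $\b_n(G)\neq0$ for some $n\geq1$.}

\section{Homology growth}

\subsection{\label{growth}}
{\it Let $(N_k)$ be a residual chain in an inner amenable group $G$.
\begin{enumerate}
\item[(i)] If $G$ is of type $FP_n$, then
$\dim_\F H_n(N_k;\F)=o([G:N_k])$ for every field $\F$.
\item[(ii)] If $G$ is of type $FP_{n+1}$, then
$\log|\tors H_n(N_k;\Z)|=o([G:N_k])$.
\end{enumerate}}

We first make the map of \ref{collapse} periodic.

\subsection{\label{periodic}}
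{\it Let $\Sigma$ be a finite set of based $n$-simplices, and let $\e>0$. For
all large $k$ there is an $N_k$-equivariant map $\varphi\colon G\to G$ such
that $\varphi(G\Sigma)$ consists of at most $3\e|\Sigma|\,[G:N_k]$ orbits of
$N_k$.}
\smallskip

Take the local map given by \ref{collapse}, over a standard $G$-set $I$. Any
two distinct points of $I$ lie in different $N_k$-orbits when $k$ is large.
Indeed, two elements, tuples or finite subgroups in the same $N_k$-orbit have
the same image in $G/N_k$, and the quotient map is eventually injective on any
finite subset of $G$.

Let $\PP_k$ be the law on $\Omega$ under which the coordinates are constant on
$N_k$-orbits, the values on different orbits being independent exponential
variables of mean one. It is $G$-invariant because $N_k$ is normal. For
$\PP_k$-almost every $\omega$, the group $N_k$ fixes $\omega$, and so
$\varphi_\omega$ is $N_k$-equivariant. On any fixed finite set of coordinates,
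$\PP_k$ agrees with $\PP$ for large $k$.

The $N_k$-orbits of simplices are represented by the $g\rho$, where $\rho$ is
based and $g$ runs over coset representatives. By invariance of $\PP_k$, the
expected number of orbits in $\varphi_\omega(G\sigma)$ is
\[[G:N_k]\sum_{\rho\ \mathrm{based}}
\PP_k\{\rho\in\varphi_\omega(G\sigma)\}.\]
By \ref{local} the sum involves finitely many coordinates, so for large $k$ it
equals $\vol(\varphi,\sigma)<3\e$. Add over $\sigma\in\Sigma$, and choose an
$N_k$-fixed $\omega$ for which the number of orbits does not exceed its
expectation.

\subsection{}
Put $q=n$ in case (i) of \ref{growth}, and $q=n+1$ in case (ii). Take a free
resolution $P_\ast$ of $\Z$ over $G$, finitely generated in degrees $\leq q$,
and an augmentation preserving $G$-chain map $\iota\colon P_\ast\to C_\ast$.
Let $K$ consist of the simplices occurring in $\iota(P_i)$ for $i\leq q$,
together with all their faces. It is a finite union of $G$-orbits. Let $\Sigma$
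be the set of its based $n$-simplices.

Given $\e>0$, let $N=N_k$ with $k$ large, and take $\varphi$ from
\ref{periodic}. The simplices of $\varphi(K)$ span an $N$-invariant subcomplex
$B_\ast\subseteq C_\ast$. The group $\Z\otimes_{\Z N}B_n$ is free abelian of
rank
\[m\leq3\e|\Sigma|\,[G:N].\]

The composite $\varphi\iota$ is an augmentation preserving chain map between
free resolutions of $\Z$ over $N$, hence a homotopy equivalence. In degrees
$\leq q$ it takes values in $B_\ast$. Therefore each class in $H_n(N;\F)$ is
represented by a cycle in $\F\otimes_{\Z N}B_n$, and
\[\dim_\F H_n(N;\F)\leq m.\]

\subsection{}
In case (ii), the isomorphism induced by $\varphi\iota$ factors as
\[H_n(\Z\otimes_{\Z N}P_\ast)\to H_n(\Z\otimes_{\Z N}B_\ast)
\to H_n(\Z\otimes_{\Z N}C_\ast).\]
So $H_n(N;\Z)$ embeds in the middle group. That group in turn embeds in the
quotient of $\Z\otimes_{\Z N}B_n\cong\Z^m$ by the boundaries of the
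$(n+1)$-simplices of $\varphi(K)$. Each such boundary has Euclidean length at
most $n+2$. By \ref{gabber},
\[\log|\tors H_n(N;\Z)|\leq m\log(n+2).\]
Since $\Sigma$ does not depend on $\e$ or $k$, both parts of \ref{growth}
follow. This answers Q 2.

\subsection{}
Normality of the $N_k$ was used in \ref{periodic}. Uschold's theorem in degree
one \cite{Us} also covers Farber sequences of subgroups which are not normal.
We do not know whether \ref{growth} holds for such sequences in higher degrees.

\end{document}
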